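# Square-root acceleration of sampling with subpolynomial dependence on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a log-concave density on $\mathbb R^d$ with condition number $\kappa$ can be sampled from a warm start, to total-variation accuracy $\varepsilon$, with $\sqrt\kappa\,(d\kappa/\varepsilon)^{o(1)}$ gradient queries. We also show that the exponent $1/2$ is optimal. The upper bound extends to smooth difference-of-convex potentials. The subpolynomial factor is explicit: well-conditioned targets can be sampled without a warm start using $\exp(O(\sqrt{\log d}\,\log\log d))$ queries.

## 1. Introduction

Luu et al. [1] study sampling from $\pi\propto e^{-V}$, with $V$ a difference of convex functions, as optimization in Wasserstein space. Their rates count exact JKO steps, each of which is an infinite-dimensional problem. The question behind this line of work is whether sampling, measured in gradient evaluations, can match optimization. Nesterov's method needs about $\sqrt\kappa$ evaluations in every dimension.

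We assume

$$V\in C^2(\mathbb R^d),\qquad -\ell I\preceq\nabla^2V\preceq LI,\qquad \operatorname{Var}_\pi u\le\alpha^{-1}\mathbb E_\pi|\nabla u|^2\ \text{ for all smooth }u, \tag{A}$$

where $0\le\ell\le L$ and $0<\alpha\le L$. Put $\kappa=L/\alpha$. Thus $V$ is a smooth difference of convex functions whose subtracted part is $\ell$-smooth. An $\alpha$-strongly convex, $L$-smooth potential satisfies (A) with $\ell=0$.

### Best previous results

Square-root acceleration and subpolynomial dimension dependence were known only separately.

- **Acceleration.** The square-root rate holds in continuous time [13]. For strongly log-concave targets, the proximal bouncy particle sampler [6] and reflected proximal dynamics [5] use $\widetilde O(\sqrt\kappa\,d^{1/4})$ queries from a warm start. Lu and Luo [7] obtain $\widetilde O(\sqrt\kappa\,d)$ from a cold start.
- **Dimension.** OpenAI [2] proved that for strongly log-concave targets with $\kappa=2$, $C_\nu d^\nu$ queries suffice for every $\nu>0$, with no explicit rate. Guo et al. [3] extended this to $C_\nu\kappa(d+\kappa+1/\varepsilon)^\nu$ under isoperimetric assumptions and suitable initialization.
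- **Lower bounds.** Gaussians need $\widetilde\Omega(\min\{\sqrt\kappa,d\})$ queries from a cold start [8]. Zhou and Suzuki [4] proved $\exp(\Omega(\log^{1/3}d))$ for $\kappa=2$, and $\Omega(\kappa)$ without convexity. Both of their bounds hold from a warm start.

### New results

Throughout, $C,c>0$ denote absolute constants. For $P\ge16$ put
$$\mathcal Q(P)=\exp\big(C\sqrt{\log P}\,\log\log P\big)=P^{o(1)}.$$
All query bounds hold on every execution.

**Theorem 1.** Assume (A), and let $M\ge1$ and $0<\varepsilon<1$. Given one sample from a law $\mu_0$ with $\chi^2(\mu_0\|\pi)\le M$, one can produce a sample within total variation $\varepsilon$ of $\pi$ using
$$\frac{\sqrt{L(\alpha+\ell)}}{\alpha}\;\mathcal Q(16\,d\kappa M/\varepsilon)$$
gradient queries. For log-concave $\pi$ the leading factor is $\sqrt\kappa$.

**Theorem 2.** There are absolute constants $c,M$ such that the following holds for $\kappa\ge M^2$. Suppose an algorithm turns one sample from any $\mu_0\le M\pi$ into a sample within total variation $c$ of $\pi$, for every Gaussian $\pi$ with $I\preceq\nabla^2V\preceq\kappa I$. Then it needs at least $c\min\{\sqrt\kappa,d\}$ value-and-gradient queries.

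Hence, for $\sqrt\kappa\le d\le\kappa^{O(1)}$, the warm-start query complexity of log-concave sampling is $\kappa^{1/2+o(1)}$. At $\ell=L$, Theorem 1 matches the $\Omega(\kappa)$ bound of [4] up to the factor $\mathcal Q$.

**Theorem 3 (cold start).** Assume (A).

(a) If $\pi$ satisfies a log-Sobolev inequality with constant $\alpha$, then $\kappa\,\mathcal Q\big(16\kappa(d+|\nabla V(x^0)|^2/L)/\varepsilon\big)$ queries suffice, starting from any point $x^0$.

(b) If $V$ is $\alpha$-strongly convex with known minimizer, then $\min\{\kappa,\sqrt{\kappa d}\}\,\mathcal Q(16d\kappa/\varepsilon)$ queries suffice.

In particular, the complexity studied in [2, 4] lies between $\exp(c\log^{1/3}d)$ and $\exp(C\sqrt{\log d}\,\log\log d)$. We do not close this gap, and we do not prove $\sqrt\kappa\,d^{o(1)}$ from a cold start.

### Method and credit

We accelerate the proximal sampler [10, 11] by using the momentum as the random seed of its conditional sampling step. The local sampler needs Gaussian noise of unit size, and fresh noise of that size would destroy the momentum. Recycled noise is harmless provided the output differs from the seed only in directions where $V$ is curved. This is property (b) of Theorem 5. The mixing proof adapts the corrector method of [12].

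The local sampler uses ideas from [2]: noisy conditional means, Gaussian transport, a stationary centering flow, Picard iteration, and absorbing noise into seeds. We give a new construction, because we need property (b) and constants that are uniform in the approximation order. The only result imported from [2] is Lemma 4. For standard facts on functional inequalities see [15].

## 2. Preliminaries and the local sampler

We write $\|\cdot\|$ for the $L^2$ norm of a random vector or tensor, with the Euclidean norm taken pointwise. Inside $W_2$, a random variable stands for its law. The letters $\zeta,\zeta'$ denote fresh standard Gaussian vectors.

Let $f\in C^2(\mathbb R^d)$ satisfy $-\eta I\preceq\nabla^2f\preceq\eta I$ with $\eta\le1/10$. For $0<s\le1$ define
$$\pi_{y,s}(dx)\propto e^{-f(x)-|x-y|^2/2s}dx,\qquad f_s(y)=-\log\mathbb E\,e^{-f(y+\sqrt s\zeta)},\qquad g_s=\nabla f_s .$$
Put $\pi_y=\pi_{y,1}$ and $S(y)=\sqrt d+|\nabla f(y)|$. The law $\pi_{y,s}$ is $\frac1{2s}$-strongly log-concave. For $X\sim\pi_{y,s}$, differentiation gives
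$$g_s(y)=\mathbb E\nabla f(X)=\frac{y-\mathbb EX}s,\qquad \nabla g_s(y)=\mathbb E\nabla^2f(X)-\operatorname{Cov}\nabla f(X). \tag{1}$$
By the Poincaré inequality and synchronous coupling, $g_s$ is $2\eta$-Lipschitz, and
$$W_2(\pi_{y,s},\pi_{y',s})\le2|y-y'|,\qquad \|X-y\|\le\sqrt{2sd}+s|g_s(y)|. \tag{2}$$
Since $|g_s(y)-\nabla f(y)|\le\eta\|X-y\|$, also
$$|g_s(y)|\le2S(y),\qquad S(y)\le2\big(\sqrt d+|g_s(y)|\big). \tag{3}$$

A *split norm* of a tensor is its operator norm as a matrix, after its slots are divided into two nonempty groups.

**Lemma 4** ([2], all-split cumulant bound). Let $\Xi$ be a random vector whose moment generating function is finite near $0$. Suppose $\operatorname{Var}u(\Xi)\le\beta\,\mathbb E|\nabla u(\Xi)|^2$ for all polynomials $u$. Then for $j\ge2$, every split norm of the $j$-th cumulant tensor of $\Xi$ is at most $C^jj^{Cj}\beta^{j/2}$.

The tensor $\nabla^jf_s(y)$ is $s^{1-j}$ times the joint cumulant of $\nabla f(X),X,\dots,X$. Applying the lemma to $\Xi=(X,\nabla f(X)/\eta)$ with $\beta=4$ gives an absolute $C_0\ge1$ such that
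$$\text{every split norm of }\nabla^jf_s\text{ is at most }\eta\,(j!)^{C_0}\qquad(j\ge2,\ \tfrac12\le s\le1). \tag{4}$$

**Theorem 5 (local sampler).** For every large integer $n$ there are $\eta\in[e^{-C\sqrt n\log n},1/10]$ and a randomized algorithm with the following properties. For any $f$ as above and inputs $y,\xi\in\mathbb R^d$, it makes at most $e^{C\sqrt n\log n}$ gradient queries and returns $\hat x$. If $\xi\sim\mathcal N(0,I)$, then:

(a) the law of $\hat x$ is within $e^{-n}S(y)$ of $\pi_y$, both in total variation and in $W_2$;

(b) for every $b\in\mathbb R^d$, writing sd for standard deviation,
$$\operatorname{sd}\langle\hat x-\xi,b\rangle\le\eta^{-1/2}\operatorname{sd}_{\pi_y}\langle\nabla f,b\rangle+e^{-n}S(y)|b| .$$

We prove Theorem 5 in Sections 4–6, after showing how it is used.

## 3. Acceleration: proof of Theorem 1

Take $n=\lceil C\log(16d\kappa M/\varepsilon)\rceil$ with $C$ large, and take $\eta$ from Theorem 5. Note that $1/\eta=e^{o(n)}$. Rescale so that $\pi\propto e^{-f}$ with $f(x)=V(\sqrt{\eta/L}\,x)$. Put
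$$U=f_1,\quad \nu=\pi*\mathcal N(0,I)\propto e^{-U},\quad \alpha_0=\frac\eta{2\kappa},\quad \ell_0=\frac{\eta\ell}L,\quad \gamma=\sqrt{\alpha_0+\ell_0}\le\tfrac12 .$$
Poincaré constants are subadditive under convolution, so $\nu$ has spectral gap at least $\alpha_0$.

**The algorithm.** Start from $y=x_0+\zeta$ with $x_0\sim\mu_0$, and an independent $p\sim\mathcal N(0,I)$. Repeat the step
$$x=\text{local sampler}(y,\ \xi=p),\qquad q=x-y,\qquad y'=x+\zeta,\qquad p'=\sqrt{1-\gamma}\,q+\sqrt\gamma\,\zeta'. \tag{5}$$
Output the last $x$.

### 3.1 An exactly invariant chain

For the analysis, follow the local sampler by the kernel of the maximal coupling from the law of $\hat x$ (for Gaussian $\xi$) to $\pi_y$. Call the result $x$, and call (5) with this $x$ the *ideal chain*. For Gaussian $p$ we have $x\sim\pi_y$ exactly, and $\mathbb P(x\ne\hat x\mid y)\le e^{-n}S(y)$.

Let $(y,p)\sim\Pi:=\nu\otimes\mathcal N(0,I)$. Then $x\sim\pi$, and $q$ is a standard Gaussian independent of $x$. Hence $(y',q)\sim\Pi$, the chain preserves $\Pi$, and $y,y'$ are conditionally i.i.d. given $x$. Expectations in §3.1 and §3.2 refer to this stationary step.

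For $b\in\mathbb R^d$ let $\sigma_b^2=\operatorname{Var}_{\pi_y}\langle\nabla f,b\rangle$. Since $(\nabla^2f)^2\preceq\eta(\nabla^2f+2\ell_0I)$, the Poincaré inequality and (1) give
$$\sigma_b^2\le2\eta\big(b^\top(\nabla^2U+2\ell_0I)b+\sigma_b^2\big).$$
Therefore $\sigma_b^2\le4\eta\,b^\top(\nabla^2U+2\ell_0I)b$, and this matrix is positive semidefinite. For vector fields $b\in H^1(\nu)$ define
$$\|b\|_*^2=\|\nabla b\|^2+\mathbb E_\nu\, b^\top(\nabla^2U+2\ell_0I)b+\alpha_0\|b\|^2 .$$
We claim that
$$\mathbb E\operatorname{Var}\big(\langle x-p,b(y)\rangle\mid y\big)\le C\|b\|_*^2 . \tag{6}$$

Under $\pi_y$, the functional $\langle\cdot,b\rangle$ has centered fourth moment $O(|b|^4)$. By Theorem 5(a) and Hölder's inequality on $\{x\ne\hat x\}$, the conditional $L^2$ norm of $\langle x-\hat x,b\rangle$ is at most $Ce^{-n/4}S(y)|b|$. With Theorem 5(b), the left side of (6) is at most $C\|b\|_*^2+Ce^{-n/2}\mathbb E_\nu S^2|b|^2$.

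Integration by parts gives $\mathbb E_\nu|\nabla U|^2u^2=\mathbb E_\nu(u^2\Delta U+2u\nabla U\cdot\nabla u)$, and hence $\mathbb E_\nu|\nabla U|^2u^2\le2d\|u\|^2+4\|\nabla u\|^2$. By (3), $\mathbb E_\nu S^2|b|^2\le C(d/\alpha_0)\|b\|_*^2$. Our choice of $n$ now gives (6).

### 3.2 Mixing

**Proposition 6.** Let $P$ be the Markov operator of the ideal chain. For mean-zero $\psi\in L^2(\Pi)$,
$$\|P^k\psi\|\le2e^{-ck\alpha_0/\gamma}\|\psi\|.$$

*Proof.* Put $\chi=\mathbb E[\psi\mid y]$ and $\psi_\perp=\psi-\chi$, and define
$$\mathcal E^2=\|\psi_\perp\|^2+\|\chi(y')-\chi(y)\|^2 .$$
Let $O$ be the operator of the momentum refresh, and let $\tilde\psi=O\psi=\chi+O\psi_\perp$. Then $\psi^+:=P\psi=\mathbb E[\tilde\psi(y',q)\mid y,p]$, and
$$\|\psi^+_\perp\|\le\|\psi^+-\chi\|\le\|\tilde\psi(y',q)-\chi(y)\|\le2\mathcal E. \tag{7}$$

*Dissipation.* We have $\|\tilde\psi\|^2\le\|\psi\|^2-\gamma\|\psi_\perp\|^2$. By Jensen's inequality,
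$$\|\tilde\psi\|^2-\|\psi^+\|^2\ge\mathbb E\operatorname{Var}(\tilde\psi(y',q)\mid x,q)\ge\mathbb E\operatorname{Var}(\chi(y')\mid x)=\tfrac12\|\chi(y')-\chi(y)\|^2 .$$
Thus
$$\|\psi^+\|^2\le\|\psi\|^2-\gamma\mathcal E^2. \tag{8}$$

*The corrector.* Let $\delta b=b\cdot\nabla U-\operatorname{div}b$ be the adjoint of $\nabla$ in $L^2(\nu)$. Bochner's identity reads
$$\|\delta b\|^2=\mathbb E\operatorname{tr}\big((\nabla b)^2\big)+\mathbb E\,b^\top\nabla^2U\,b. \tag{9}$$
Since $\nabla^2U$ is bounded, this identity and the estimates below extend from $C_c^\infty$ to $H^1(\nu)$ by density.

Take $b=\nabla(\delta\nabla)^{-1}\chi$, and put $\omega=\gamma/\sqrt{\alpha_0}\ge1$. Then $\delta b=\chi$ and $\|b\|\le\alpha_0^{-1/2}\|\chi\|$. By (9), $\|b\|_*\le2\omega\|\chi\|$. Define
$$\mathcal C(\psi)=\langle p\cdot b,\psi\rangle,\qquad\text{so that}\qquad|\mathcal C(\psi)|\le\alpha_0^{-1/2}\|\chi\|\,\|\psi_\perp\| .$$
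Let $\chi^+,b^+$ correspond to $\psi^+$, and put $\mathcal I=p\cdot b(y)-q\cdot b(y')$. Then
$$\mathcal C(\psi^+)-\mathcal C(\psi)=\mathbb E[\mathcal I\,\tilde\psi(y',q)]+(\sqrt{1-\gamma}-1)\,\mathcal C(\psi)+\langle p\cdot(b^+-b),\psi^+_\perp\rangle . \tag{10}$$

Write $Qu(y)=\mathbb E[u(y')\mid y]$. The Gaussian Poincaré inequality given $x$, and the identity $\nabla Qu=\operatorname{Cov}(x,u(y')\mid y)$, give
$$\|u(y')-u(y)\|\le\sqrt2\,\|\nabla u\|,\qquad\|Qu-u\|+\|\nabla Qu\|\le3\|u(y')-u(y)\| . \tag{11}$$
Applied to the coordinates of $b$, with (9), these yield $\|Qb-b\|+\|\delta(Qb-b)\|\le C\|\nabla b\|$.

*First term of (10).* Since $y=x-q$, Gaussian integration by parts in $q$ gives $\mathbb E[\mathcal I\,u(y)]=\mathbb E[b(y')\cdot\nabla u(y)]$. Hence
$$\mathbb E[\mathcal I\mid y]=\delta Qb=\chi+\delta(Qb-b).$$

To bound the conditional variance, write $\mathcal I=(p-q)\cdot b(y)-q\cdot(b(y')-b(y))$. The first part is controlled by (6). For the second, apply the Poincaré inequality in $(x,\zeta)$ given $y$. Its gradients are sums of $b(y')-b(y)$ and $\nabla b(y')^\top q$. Both have norm $O(\|\nabla b\|)$, by (11) and the independence of $q$ and $y'$. Altogether $\|\mathcal I\|\le C\omega\|\chi\|$.

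Moreover, by (11),
$$\langle\delta(Qb-b),\chi\rangle=\langle\delta(Qb-b),\chi-Q\chi\rangle+\langle Qb-b,\nabla Q\chi\rangle=O(\|\nabla b\|\,\mathcal E).$$
With (7), the first term of (10) is at least $\|\chi\|^2-C\omega\|\chi\|\mathcal E$.

*Other terms of (10).* The second has absolute value at most $\omega\|\chi\|\mathcal E$. For the third, exchangeability of $y,y'$ gives
$$\langle\chi^+-\chi,u\rangle=\mathbb E\Big[(u(y)-u(y'))\Big(O\psi_\perp(y',q)+\tfrac12\big(\chi(y')-\chi(y)\big)\Big)\Big]\le C\|\nabla u\|\,\mathcal E .$$
By duality $\|b^+-b\|\le C\mathcal E$. So by (7) the third term is $O(\mathcal E^2)$.

*Conclusion.* For an absolute $C_1\ge1$, we have shown
$$\mathcal C(\psi^+)-\mathcal C(\psi)\ge\tfrac12\|\chi\|^2-C_1\omega^2\mathcal E^2.$$
Put $\lambda=\gamma/(2C_1\omega^2)=\alpha_0/(2C_1\gamma)$ and $\mathcal H(\psi)=\|\psi\|^2-\lambda\,\mathcal C(\psi)$. Then $\frac34\|\psi\|^2\le\mathcal H(\psi)\le\frac54\|\psi\|^2$, and (8) gives
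$$\mathcal H(\psi^+)\le\mathcal H(\psi)-\tfrac\gamma2\mathcal E^2-\tfrac\lambda2\|\chi\|^2\le\big(1-\tfrac{2\lambda}5\big)\mathcal H(\psi).\qquad\square$$

By duality, after $k=\lceil C(\gamma/\alpha_0)\log(2M/\varepsilon)\rceil$ steps the ideal output is within total variation $\varepsilon/2$ of $\pi$.

Every law along the ideal chain has $\chi^2$ divergence at most $M$ from $\Pi$, and $\mathbb E_\nu S\le4\sqrt d$. By Cauchy–Schwarz, the probability that $x\ne\hat x$ at some step is at most $k(8M\sqrt d\,e^{-n})^{1/2}\le\varepsilon/2$. Outside this event the real and ideal chains coincide.

Finally, $\gamma/\alpha_0\le2\eta^{-1/2}\sqrt{L(\alpha+\ell)}/\alpha$. This proves Theorem 1. $\square$

## 4. Two transport flows and their brackets

In Sections 4 and 5, $F$ is any $C^2$ potential with Hessian bounded by $\eta\le1/10$. We write $F_s$ and $\pi^F_{y,s}$ for the objects of Section 2, and put $m=\nabla F_1(0)$. Let $K$ be a large integer.

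For $Y=(Y_1,Y_2)=(Z,G)\in(\mathbb R^d)^2$ and $a\in\mathbb R^2$ with $|a|^2\le\frac12$, put $a\cdot Y=a_1Z+a_2G$ and
$$q_a(dY)\propto e^{-|Y|^2/2-F_{1-|a|^2}(a\cdot Y)}dY,\qquad H_j=\nabla^jF_{1-|a|^2}(a\cdot Y).$$
The law $q_0$ is standard Gaussian. By the semigroup property, the normalizing constant does not depend on $a$, and
$$\int\pi^F_{a\cdot Y,\,1-|a|^2}\;q_a(dY)=\pi^F_{0,1}. \tag{12}$$

Let $\partial_{i\mu}$ be the derivative in coordinate $\mu$ of $Y_i$. Its adjoint in $L^2(q_a)$ is $\delta_{i\mu}=Y_{i\mu}+a_i(H_1)_\mu-\partial_{i\mu}$. Repeated Greek indices are summed. Define
$$D_l=\partial_{a_l}-(H_1)_\mu\partial_{l\mu}\qquad(l=1,2).$$
The equation $\partial_sF_s=\frac12\Delta F_s-\frac12|\nabla F_s|^2$ gives $\partial_{a_l}\log q_a=-\delta_{l\mu}(H_1)_\mu$. This is the continuity equation for $D_l$. So the flow of $D_l$ for time $t$ carries $q_a$ to $q_{a+te_l}$.

Differentiating the same equation, and computing commutators, gives
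$$D_lH_j=\delta_{l\mu}(\nabla_\mu H_j)+a_l\sum_{\emptyset\ne E\subsetneq[j]}(H_{|E|+1})_{E,\mu}\,(H_{j-|E|+1})_{E^c,\mu}, \tag{13}$$
$$[D_l,\delta_{i\mu}]u=a_i\,\delta_{l\nu}\big((H_2)_{\mu\nu}u\big),\qquad[\partial_{l\nu},\delta_{i\mu}]=\mathbf 1_{l=i,\,\mu=\nu}+a_ia_l(H_2)_{\mu\nu}, \tag{14}$$
$$H_j\,\delta_{i\mu}u=\delta_{i\mu}(H_ju)+a_i(\nabla_\mu H_j)u. \tag{15}$$
Here $\nabla_\mu H_j$ is $H_{j+1}$ with one index equal to $\mu$. These identities use only the chain rule and the equation for $F_s$. They therefore remain valid when the entries of the symmetric tensors $H_j$ are treated as indeterminates.

**Lemma 7.** There is $B=K^{O(1)}$, $B\ge4$, with the following property. Let $\mathsf w$ be a word in $D_1,D_2$ of length $1\le k\le(K+2)^2$. Then there is a polynomial identity $\mathsf wH_1=\sum_{p\ge1}\Psi_p$ such that
$$\sum_p\eta^{-p}\|\Psi_p\|_{L^2(q_a)}\le\sqrt d\,B^k .$$
At $a=0$, $\Psi_p$ is homogeneous of degree $p$ in the entries of the $H_j$. In particular $\|\mathsf wH_1\|_{L^2(q_a)}\le\eta\sqrt d\,B^k$.

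*Proof.* A *diagram* is an ordered list of vertices, each a tensor $H_j$ with $j\ge2$ legs. One leg is the input. Some pairs of legs on different vertices are contracted, and the remaining legs are outputs. A leg is *backward* if it is the input or is contracted with an earlier vertex, and *forward* otherwise. We require every vertex to have a leg of each kind.

As a map from its input to its outputs, a diagram is a composition of split matrices tensored with identities. By (4), a diagram with $p$ vertices therefore has Euclidean norm at most $\sqrt d\,\eta^p\prod(j!)^{C_0}$.

A *monomial* is a diagram with operators $\delta$ contracted against $r$ distinct outputs, multiplied by a product of coordinates of $a$. Its *weight* is $A^r\prod(j!)^{C_0}$, with $A$ chosen below. Its *order* is its number of legs plus $r$. For example, $D_lH_1=\delta_lH_2$ is a monomial of order 3.

Apply $D_l$ or $\partial_l$ to a monomial. By (13)–(15) and the Leibniz rule, the result is a signed sum of monomials, each obtained by one of the following moves.

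1. Differentiate a factor $a_i$, or delete a $\delta$ and leave its output free.
2. Add an output to a vertex. For $D_l$ this output carries a new $\delta$.
3. Add an edge between two different vertices.
4. Split a vertex as in (13). Both parts are nonempty, so one part contains a backward leg and the other a forward leg. Place them consecutively in that order.
5. Replace a $\delta$ by a new last vertex $H_2$ with one output, as in (14). For $D_l$ this output carries a $\delta$. Move the new vertex inside using (15). Each $\delta$ that it passes either stays or becomes an edge to the new vertex.

Each move preserves the requirement on legs. The operator $D_l$ raises the order by at most 2. The operator $\partial_l$ raises the order by at most 1 and does not raise $r$. The number of factors $a_i$ never exceeds the number of legs. All orders that occur in this proof are at most $k_*=2(K+2)^2+2$.

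Adding a leg multiplies the weight by at most $k_*^{C_0}$. For move 4,
$$\sum_{i=1}^{j-1}\binom ji\big((i+1)!\,(j-i+1)!\big)^{C_0}\le k_*^{2C_0+1}(j!)^{C_0}.$$
In move 5 the choices contribute a total factor at most $2^{C_0}(1+k_*^{C_0}/A)^{k_*}$, which is at most $3\cdot2^{C_0}$ if $A\ge k_*^{C_0+1}$. For such $A$, there is thus $A_0=K^{O(1)}$, independent of $A$, such that $\partial_l$ multiplies total weight by at most $A_0$, and $D_l$ by at most $A_0A$. Take $A_0\ge k_*^{C_0+1}$, $A=A_0+2$ and $B=A_0A$.

It remains to show that a monomial with $p$ vertices has $L^2(q_a)$ norm at most $\sqrt d\,\eta^p$ times its weight. This was shown above for $r=0$. Identity (9) for $q_a$ gives $\|\delta_{i\mu}u_\mu\|\le\|\partial_iu\|+2\|u\|$, since all functions here are smooth with polynomial growth. No move removes a vertex, so the claim follows by induction on $r$.

Let $\Psi_p$ collect the monomials with $p$ vertices. At $a=0$ the operators $\delta$ do not involve $F$, which gives the homogeneity. $\square$

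Put $\rho=1/B$ and define
$$v=\sum_{k=1}^{K-1}\frac{\rho^k}{k!}\operatorname{ad}_{D_1}^kD_2,\qquad\text{where }\operatorname{ad}_{D_1}=[D_1,\cdot\,].$$
Brackets have no $\partial_a$ component. So $v$ restricts to a polynomial vector field on the fibre $a=0$, and from now on $v$ denotes this restriction.

**Lemma 8.** The flow of $v$ exists for almost every starting point and preserves the standard Gaussian law. For $1\le l\le K+2$,
$$\|v^lY\|\le\sqrt d\,(7B\eta)^l.$$

*Proof.* For compactly supported $u$ we have $\int D_iu\,dq_a=\partial_{a_i}\int u\,dq_a$. Brackets therefore integrate to zero, and the local flow of $v$ preserves $q_0$. The expected path length up to time $t$, or up to explosion, is at most $t\,\mathbb E|vY|<\infty$. So almost surely there is no explosion.

We have $D_iY_j=-\mathbf 1_{i=j}H_1$. Expand $v^lY$ into words and apply Lemma 7. The total weight is at most
$$\Big(\sum_{k\ge1}\frac{(2\rho)^k}{k!}B^{k+1}\Big)^l\le(7B)^l.$$
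At $a=0$ the $H_j$ do not depend on $Y$, and every monomial in the coefficients of $v$ has degree at least one in them. So $v^lY$ has no homogeneous part of degree below $l$. The monomials with fewer than $l$ vertices therefore cancel, and each remaining one carries a factor $\eta^l$. $\square$

## 5. One step, using exact smoothed gradients

An *expression* for $F$ is a finite tree, defined recursively as
$$u=w+\sum_{i=1}^kc_i\,\nabla F_{\tau_i}(z_i),\qquad k\ge0 .$$
Here $w\in\mathbb R^d$ is the *offset*, $c_i\ne0$, the *scales* $\tau_i$ lie in $(0,1]$, and the *arguments* $z_i$ are expressions. The $\nabla F_{\tau_i}(z_i)$ are the *top terms*, and $\sum|c_i|$ is the *mass*. The *shape* of an expression is everything except its offsets. We use the same letter for an expression and its value.

**Lemma 9.** There is $N=K^{O(1)}$ with the following property. Suppose $0<t\le T$, $T\ge1$ and $NT\eta\le1$. Then there are expressions $\mathsf T,\mathsf C$, built from two vectors $Z,G$ by a rule depending only on $(K,t,T)$, such that:

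(i) $\mathsf T$ has offset $\rho Z$ and mass at most $N$. $\mathsf C$ has offset $0$ and mass at most $Nt/T$. Every argument inside them has offset $a_1Z+a_2G$ with $a\in[0,\rho]^2$, and mass at most $NT$. All of these have at most $N$ top terms, and all scales lie in $[\frac12,1]$.

If $(Z,G)$ is standard Gaussian and $\epsilon=2^{-K}(\sqrt d+|m|)$, then also:

(ii) $W_2(\mathbb E\,\pi^F_{z,\tau},\pi^F_{0,1})\le\epsilon$ for $(z,\tau)=(\mathsf T,1-\rho^2)$, and for every top term $\nabla F_\tau(z)$ of $\mathsf T$ or $\mathsf C$;

(iii) $W_2\big(\nabla F_{1-\rho^2}(\mathsf T)+\mathsf C-G/t,\ \mathcal N(m,t^{-2}I)\big)\le\eta\epsilon$.

*Proof.* Write $\epsilon'$ for any bound of the form $K^{O(1)}4^{-K}(\sqrt d+|m|)$. For large $K$ it is at most $\epsilon$.

*Collocation.* Let $t_0,\dots,t_K$ be the Chebyshev nodes of an interval $[0,T']$, with Lagrange basis $\phi_i$. Then $\sum|\phi_i|\le K$, and Markov's inequality gives $\sum|\phi_i'|\le2K^3/T'$.

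Suppose $X_u=X_0+\int_0^ub_{u'}\,du'$ is a random curve. Assume that $b_u$ is within $e$, in $L^2$, both of a polynomial in $u$ of degree $K$ and of $\hat b(u,X_u)$. Assume also that $\hat b(u,\cdot)$ is $\lambda$-Lipschitz with $\lambda KT'\le\frac14$. Define
$$X^0_u=X_0,\qquad X^{k+1}_u=X_0+\sum_i\Big(\int_0^u\phi_i\Big)\,\hat b(t_i,X^k_{t_i}).$$
The errors $e_k=\sup_u\|X^k_u-X_u\|$ satisfy $e_{k+1}\le3KT'e+\lambda KT'e_k$. Hence
$$e_k\le4KT'e+(\lambda KT')^k\,T'\sup_u\|b_u\|. \tag{16}$$
Each $X^k_u$ is 2-Lipschitz in $X_0$. We always use $K+2$ iterations.

*Transport.* Start from $a=0$ and Gaussian $Y$. Follow $D_1$ for time $\rho$, then $D_2$ for time $u\in[0,\rho]$, then $D_1$ for time $-\rho$. Call the endpoint $Y(u)$.

At each point of this path the law is the corresponding $q_a$. By Lemma 7, on each segment the velocity is within $\eta\sqrt d/(K+1)!$ of its Taylor polynomial of degree $K$. Its norm is at most $|m|+3\eta\sqrt d$. Applying (16) to the three segments gives a pair of expressions $\hat Y(u)$, with offset $Y$, such that $\|\hat Y(u)-Y(u)\|\le\eta\epsilon'$.

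Let $Z^\rho$ be the first component after the first segment. It depends only on $Z$. Let $\mathsf T(Z)$ be $\rho$ times its approximation, and put $h(Z)=\nabla F_{1-\rho^2}(\rho Z^\rho)$.

*The field $v$.* Expand along the three segments in turn. By Lemma 7, $Y(u)$ is within $\eta\epsilon'$ of
$$\mathsf p(u)=\sum_{i+l+j\le K}\frac{\rho^j\,u^l\,(-\rho)^i}{j!\,l!\,i!}\,D_1^jD_2^lD_1^iY\Big|_{a=0}.$$
The binomial formula for $\operatorname{ad}_{D_1}^k$ gives $\mathsf p'(0)=vY-(0,m)$. Using nodes on $[0,\rho]$, define
$$\hat v(Y)=\sum_i\phi_i'(0)\big(\hat Y(t_i)-Y\big)+\big(0,\nabla F_1(0)\big).$$
Since $\sum_i\phi_i'(0)=0$, we get $\|\hat v(Y)-vY\|\le\eta\epsilon'$. The two components of $\hat v$ are expressions with offset $0$ and mass $K^{O(1)}$, and $\hat v$ is $K^{O(1)}\eta$-Lipschitz.

Since $D_1G=0$, Taylor's formula also gives
$$vG=-\sum_{k=1}^{K-1}\frac{\rho^k}{k!}D_1^kH_1,\qquad\big\|vG+h(Z)-m\big\|\le\eta\epsilon'. \tag{17}$$

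*The flow of $v$.* Let $(Z_u,G_u)$, $0\le u\le T$, be the stationary flow of $v$ started at $(Z,G)$. Take $N$ to be a sufficiently large power of $K$. By Lemma 8 and $NT\eta\le1$, the velocity is within $\eta\epsilon'$ of a polynomial of degree $K$. By (17), so is $h(Z_u)$.

Apply (16) with $\hat b=\hat v$. This gives expressions $\hat Z_u$ with offset $Z$, mass $K^{O(1)}T$, and $\|\hat Z_u-Z_u\|\le\epsilon'$. Using nodes on $[0,T]$, set
$$\mathsf T=\mathsf T(Z),\qquad\mathsf C=\sum_i\omega_i\,\nabla F_{1-\rho^2}\big(\mathsf T(\hat Z_{t_i})\big),\qquad\omega_i=\frac1t\int_0^t\big(\phi_i(u)-\phi_i(0)\big)\,du .$$
Then $\sum|\omega_i|\le2K^3t/T$. Every argument has the form $a\cdot Y'$, where $Y'$ is a collocation iterate for $v$ plus at most $3(K+1)$ transport terms. This proves (i).

In (ii), each $z$ is within $\epsilon'$ of some $a\cdot Y'$ with $Y'\sim q_a$ and $\tau=1-|a|^2$. So (ii) follows from (12) and (2).

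For (iii), polynomial approximation shows that $\nabla F_{1-\rho^2}(\mathsf T)+\mathsf C$ is within $\eta\epsilon'$ of $\frac1t\int_0^th(Z_u)\,du$. By (17), this average is within $\eta\epsilon'$ of $m-(G_t-G)/t$. Since $G_t$ is standard Gaussian, (iii) follows. $\square$

## 6. Using true gradients: proof of Theorem 5

Set $K=20n$, $J=\lceil20n/\rho^2\rceil$ and $R=\lceil\sqrt n\rceil+1$. Enlarge $N=n^{O(1)}$ so that $N\ge\max\{J,n,1/\rho\}$. Put
$$\Gamma_r=N^{5(r+1)},\qquad\eta=N^{-100R},\qquad\text{so that }\Gamma_R\le\eta^{-1/10}.$$

Expressions now refer to $f$. Call a term $g_s(u)$, with $u=w+\sum_{i\le k}c_ig_{\tau_i}(z_i)$, *$r$-bounded* if
$$k\le(r+1)N,\qquad\sum_i|c_i|\max\{1,\tau_i/s\}\le\Gamma_r, \tag{18}$$
and each $g_{\tau_i}(z_i)$ is $r$-bounded. Its *size* $\mathsf S$ is the maximum of $S(w)$ over all offsets $w$ in its tree. For $r\le R$, induction using (3) gives $|g_s(u)|\le4\mathsf S$.

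### 6.1 The procedures

The algorithm knows the tree of an expression but not its value. The procedure $\mathrm{Eval}_r(u,\sigma)$ aims at the law $\mathcal N(u,\sigma^2I)$, and $\mathrm{Gate}_r(g_s(u),\sigma)$ aims at $\mathcal N(g_s(u),\sigma^2I)$. All calls use fresh randomness.

**$\mathrm{Eval}_r(u,\sigma)$** returns $w+\sum_ic_i\,\mathrm{Gate}_r\big(g_{\tau_i}(z_i),\ \sigma/(|c_i|\sqrt k)\big)$. If $k=0$ it returns $w+\sigma\zeta$.

**$\mathrm{Gate}_r(g_s(u),\sigma)$** returns $\sigma\zeta$ if $r=R$. Otherwise put $u_0=u$, $s_j=s(1-\rho^2)^j$ and $\sigma'=\sigma/\sqrt{2J}$. For $j=0,\dots,J-1$ do the following.

1. Compute $w_j=\mathrm{Eval}_{r+1}(u_j,\rho\sqrt{s_j})$, and draw a standard Gaussian $G_j$.
2. Take the expressions of Lemma 9 for $F(z)=f(u_j+\sqrt{s_j}\,z)$, whose Hessian is bounded by $\eta s_j$, with
$$Z=\frac{w_j-u_j}{\rho\sqrt{s_j}},\qquad G=G_j,\qquad t=\frac1{\sigma'\sqrt{s_j}},\qquad T=\frac{N^3\Gamma_r}{s_j}.$$
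Put $u_{j+1}=u_j+\sqrt{s_j}\,\mathsf T$ and $k_j=\mathsf C/\sqrt{s_j}$.
3. Compute $o_j=\mathrm{Eval}_{r+1}(k_j,\sigma')$.

Return $\nabla f(w_{J-1})+\sum_j(o_j-\sigma'G_j)$.

Step 2 is a symbolic substitution and needs no queries. Indeed, $\nabla F_\tau(z)=\sqrt{s_j}\,g_{s_j\tau}(\tilde z)$ with $\tilde z=u_j+\sqrt{s_j}\,z$. An argument $z=a_1Z+a_2G+\sum c_i\nabla F_{\tau_i}(z_i)$ thus becomes
$$\tilde z=\Big(1-\frac{a_1}\rho\Big)u_j+\frac{a_1}\rho\,w_j+\sqrt{s_j}\,a_2G_j+s_j\sum_ic_i\,g_{s_j\tau_i}(\tilde z_i), \tag{19}$$
which is an expression with known offsets. For $u_{j+1}$ we have $a=(\rho,0)$. So its offset is $w_j$, and it inherits no top terms from $u_j$.

### 6.2 Admissible calls

For $\theta\le\frac18$, say that a call of $\mathrm{Gate}_r$ is *$\theta$-admissible* if its term is $r$-bounded and $\sqrt s/\sigma\le\theta\Gamma_r$. Consider such a call with $r<R$.

Lemma 9 applies, because $t/T\le\theta/N^2$ and $NT\eta s_j=N^4\Gamma_r\eta\le1$. Hence $k_j$ has mass at most $\theta/N$.

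Each $g_{s_j}(u_j)$ satisfies (18) at its top level, since for $j\ge1$ the two quantities there are at most $N$ and $2N$. By (19), every new argument has at most $(r+2)N$ top terms, with weighted sum at most $2\Gamma_r+2N^4\Gamma_r\le\Gamma_{r+1}$. So all terms built are $(r+1)$-bounded.

In the sub-calls of step 1, the ratio $\sqrt{\text{scale}}/\text{noise}$ is at most $N^2\Gamma_r$. In step 3 it is at most $(\theta/N)\sqrt N\sqrt{2J}\,\theta\Gamma_r\le2\theta^2\Gamma_r$. Therefore
$$\text{step 1 makes }\tfrac18\text{-admissible calls, and step 3 makes }\theta^2\text{-admissible calls.} \tag{20}$$

By downward induction on $r$, the output has the form
$$\sigma\xi'+\sum_i\beta_i\nabla f(x_i),\qquad\sum_i|\beta_i|\le2 .$$
Here $\xi'$ is a standard Gaussian that is a linear combination of the Gaussians drawn inside the call. Its coefficients and the $\beta_i$ do not depend on $f$ or on the offsets.

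Define the *error* of the call as
$$\sup\frac{W_2\big(\text{output},\ \mathcal N(g_s(u),\sigma^2I)\big)}{\mathsf S}+\eta\sum_i|\beta_i|\,\sup\frac{W_2(x_i,\pi_{u,s})}{\mathsf S},$$
where each supremum is over the offsets, with the shape fixed. Let $e_r(\theta)$ be the supremum of the error over $\theta$-admissible calls of $\mathrm{Gate}_r$.

**Lemma 10.** We have $e_r(\theta)\le4$ for all $r\le R$. For $r<R$,
$$e_r(\theta)\le N^3e^{-10n}+3\theta\,e_{r+1}(\theta^2)+\sqrt\eta\;e_{r+1}(\tfrac18). \tag{21}$$

*Proof.* At $r=R$ the bound $4$ follows from $|g_s(u)|\le4\mathsf S$. For $r<R$ it follows from (21). So assume it at level $r+1$, and put $e'=e_{r+1}(\frac18)$. Let $\mathsf S_j$ be the largest size of a term present before round $j$, so that $\mathsf S_0=\mathsf S$.

Condition on the past before round $j$. We can couple $w_j$ with $w_j^*\sim\mathcal N(u_j,\rho^2s_jI)$, independently of $G_j$, so that
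$$\|w_j-w_j^*\|\le\Gamma_re'\,\mathsf S_j. \tag{22}$$
With $w_j^*$ in place of $w_j$, the pair $(Z,G)$ is standard Gaussian, so Lemma 9(ii) and (iii) apply. By (19) and induction on the tree, every argument is 2-Lipschitz in $w_j$.

*Sizes.* Let $\bar w$ be the offset of $u_j$. By (19), $\mathsf S_{j+1}\le\mathsf S_j+\eta(|w_j-\bar w|+|G_j|)$. By (22) and $e'\le4$, the conditional $L^2$ norm of the right side is at most $(1+10\eta\Gamma_r)\mathsf S_j$. Hence $\|\mathsf S_j\|\le3\mathsf S$ for all $j\le J$.

*The output.* Put $A_j=g_{s_j}(u_j)+\sum_{i<j}(o_i-\sigma'G_i)$. Apart from the errors of the calls in step 3, Lemma 9(iii) and (22) bound the conditional distance from $A_{j+1}$ to $\mathcal N(A_j,2\sigma'^2I)$ by
$$\big(5\cdot2^{-K}+8\eta\Gamma_re'\big)\,\mathsf S_j .$$
Convolution does not increase $W_2$. So these bounds add up to a bound on $W_2\big(A_J,\mathcal N(g_s(u),\sigma^2I)\big)$.

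Since $s_J\le e^{-20n}$ and $u_J$ has mass at most $Ns_{J-1}$, (2) gives
$$W_2\big(\text{point mass at }w_{J-1},\ \pi_{u_J,s_J}\big)\le N^2e^{-10n}\,\mathsf S_J. \tag{23}$$
The output differs from $A_J$ by at most $\eta$ times this quantity.

*The points $x_i$.* Let $g_\tau(z)$ be either $g_{s_{j+1}}(u_{j+1})$ or a top term of $u_{j+1}$ or $k_j$. By Lemma 9(ii), (22) and (2), the conditional mixture of $\pi_{z,\tau}$ is within $(5\cdot2^{-K}+4\Gamma_re')\mathsf S_j$ of $\pi_{u_j,s_j}$. Summing over rounds,
$$W_2(\mathbb E\,\pi_{z,\tau},\ \pi_{u,s})\le3J\big(5\cdot2^{-K}+4\Gamma_re'\big)\,\mathsf S. \tag{24}$$
Each $x_i$ is either $w_{J-1}$ or belongs to a call in step 3. Its distance to $\pi_{u,s}$ is therefore bounded by (24), plus either (23) or its distance within that call.

*Total.* The calls in step 3 have total mass at most $J\theta/N\le\theta$. So both parts of their errors together contribute at most $3\theta\,e_{r+1}(\theta^2)$. The terms containing $e'$ total at most $48J\eta\Gamma_re'\le\sqrt\eta\,e'$. The remaining terms total at most $N^3e^{-10n}$. $\square$

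Unroll (21) from $r\in\{0,1\}$. There are at most $2^R$ paths to depth $R$. Any $\lceil\log_2n\rceil+1$ consecutive steps of a path contain a factor at most $\sqrt\eta$: either the last term of (21) is used, or $\theta$ is squared until $3\theta\le3\cdot8^{-n}$. Each path contains at least $\sqrt n/(4\log n)$ disjoint such blocks, and $\sqrt\eta\le n^{-50\sqrt n}$. Thus, for large $n$,
$$e_0(\tfrac18),\ e_1(\tfrac18)\ \le\ 2N^3e^{-10n}+4\cdot2^Re^{-12n}\ \le\ e^{-9n}. \tag{25}$$

### 6.3 The sampler

Run $\mathrm{Gate}_0(g_1(y),1)$, and return $\hat x=w_{J-1}+e^{-2n}\zeta$. Each call makes at most one query and at most $2N^3$ sub-calls. So there are at most $(2N^3)^R=e^{O(\sqrt n\log n)}$ queries.

By (25), $W_2(w_{J-1},\pi_y)\le e^{-9n}S(y)/\eta\le e^{-8n}S(y)$. This gives the $W_2$ bound in (a). For total variation, Pinsker's inequality gives, with $\sigma=e^{-2n}$,
$$\mathrm{TV}\big(\hat x,\ \pi_y*\mathcal N(0,\sigma^2I)\big)\le e^{-8n}S(y)/\sigma,\qquad\mathrm{TV}\big(\pi_y*\mathcal N(0,\sigma^2I),\ \pi_y\big)\le\sigma\sqrt d .$$
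The second bound uses that translating $\pi_y$ by $z$ costs at most $|z|^2$ in relative entropy. This proves (a).

Since $u_{j+1}$ has offset $w_j$, adding the outputs of step 1 gives
$$w_{J-1}=y+\sqrt{1-s_J}\;\xi+\sum_i\beta_i'\nabla f(x_i'),\qquad\sum_i|\beta_i'|\le2N^2\le\eta^{-1/2}.$$
Here $\xi=\sum_k\lambda_k\zeta_k$, where the $\zeta_k$ are the Gaussians drawn and $\lambda$ is a fixed unit vector. To accept $\xi$ as an input, draw all the $\zeta_k$ in advance and replace each by $\zeta_k+\lambda_k(\xi-\sum_l\lambda_l\zeta_l)$. For Gaussian $\xi$ their joint law is unchanged.

The $x_i'$ belong to calls of $\mathrm{Gate}_1$ on top terms of the $u_j$. By (24) and (25), $\eta\sum_i|\beta_i'|\,W_2(x_i',\pi_y)\le e^{-8n}S(y)$. Also
$$\operatorname{sd}\langle\nabla f(x_i'),b\rangle\le\operatorname{sd}_{\pi_y}\langle\nabla f,b\rangle+\eta|b|\,W_2(x_i',\pi_y).$$
The triangle inequality for standard deviations now proves (b). $\square$

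## 7. Cold start: proof of Theorem 3

(a) We follow the reduction of [3]. Start from $\mathcal N(x^0,I/L)$. Its relative Fisher information is at most $2|\nabla V(x^0)|^2+8Ld$. By the log-Sobolev inequality, its relative entropy is at most $E_0=\kappa(4d+|\nabla V(x^0)|^2/L)$.

Run (5) with $\gamma=1$. The ideal chain is then the proximal sampler. By [11, Theorem 3], its relative entropy after $k$ steps is at most $(1+\eta/\kappa)^{-2k}E_0$. So $k=O((\kappa/\eta)\log(E_0/\varepsilon))$ steps suffice.

Along this chain, Talagrand's inequality gives $\mathbb E\,S(y)\le3\sqrt d+\sqrt{2\kappa E_0}$. By Theorem 5(a) with $n=\lceil C\log(E_0/\varepsilon)\rceil$, the real and ideal chains agree with probability at least $1-\varepsilon/2$.

(b) The factor $\kappa$ comes from (a). For the other bound, place the minimizer at $0$. For $\lambda\ge\alpha$ let $\pi^\lambda\propto e^{-V-(\lambda-\alpha)|x|^2/2}$, with log-normalizer $\varphi(\lambda)$. Strong convexity gives $\varphi''(\lambda)=\frac14\operatorname{Var}|x|^2\le d/\lambda^2$. So for $\lambda'\le\lambda\le(1+d^{-1/2})\lambda'$,
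$$\log\big(1+\chi^2(\pi^\lambda\|\pi^{\lambda'})\big)=\varphi(2\lambda-\lambda')-2\varphi(\lambda)+\varphi(\lambda')\le1 .$$
For $\lambda=Ld$, the law $\mathcal N(0,I/(\lambda+L))$ has density at most $\sqrt e$ with respect to $\pi^\lambda$.

Apply Theorem 1 along $O(\sqrt d\log(2\kappa d))$ values of $\lambda$, decreasing geometrically from $Ld$ to $\alpha$. Each target has condition number at most $\kappa$, and the total-variation errors add. $\square$

## 8. The lower bound: proof of Theorem 2

We adapt the Wishart argument of [8, 9] to allow an initial sample. By rescaling and padding with known coordinates, it suffices to rule out $k=\lfloor d/2\rfloor$ queries for precision matrices with spectrum in $[1/(Md),Md]$.

Let $W=XX^\top$, where $X$ is a $d\times d$ standard Gaussian matrix. Let $\pi_W=\mathcal N(0,W^{-1})$ and draw $x_0\sim\pi_W$. Run the algorithm on $x_0$ with $k$ queries, and call its output $x_1$.

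The variable $|x_0|^2$ is distributed as a ratio $\chi_d^2/\chi_1^2$. So there is an absolute $C_2$ such that, with $\mathcal B=\{|x|^2\le C_2d\}$, the event $E=\{x_0\in\mathcal B\}$ has probability at least $0.99$.

Call $W$ *valid* if its spectrum is in the range above and $\pi_W(\mathcal B)\ge1/M$. We use Edelman's bound $\mathbb P(\lambda_{\min}(W)\le t/d)\le\sqrt t$ [14], together with $\mathbb E\lambda_{\max}(W)\le Cd$. They give $\mathbb P(E,\ W\text{ invalid})\le C/\sqrt M$.

Given $E$ and a valid $W$, the law of $x_0$ is at most $M\pi_W$. So the law of $x_1$ is within $c$ of $\pi_W$. For small $c$ and large $M$, this gives $\mathbb P(E,\ x_1\in\mathcal B)\ge\frac12$. On the event $E_t=\{\lambda_{\min}(W)\le t/d\}$ we have $\pi_W(\mathcal B)\le\sqrt{C_2t}$. Therefore
$$\mathbb P(E,\ x_1\in\mathcal B,\ E_t)\le C/\sqrt M+\big(c+\sqrt{C_2t}\big)\sqrt{C_2}\;t. \tag{26}$$

We now bound the same probability from below. The joint density of $(W,x_0)$ is proportional to $\exp\big(-\frac12\operatorname{tr}W(I+x_0x_0^\top)\big)$. Put $\Sigma=(I+x_0x_0^\top)^{1/2}$. Then $W'=\Sigma W\Sigma$ is independent of $x_0$ and has density proportional to $e^{-\operatorname{tr}W'/2}$ on the positive definite cone. Given $x_0$, a query to $W$ is equivalent to a query to $W'$.

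This law is rotation invariant. Given the first column, the Schur complement has the same law in one dimension less. By induction, after $k$ adaptive queries there is an iterated Schur complement $\widetilde W$, of dimension $d-k$, which has this law and is independent of $(x_0,x_1)$. Also $\lambda_{\min}(W)\le\lambda_{\min}(W')\le\lambda_{\min}(\widetilde W)$.

Translating the cone by $zI$ shows that $\mathbb P(\lambda_{\min}(\widetilde W)>z)=e^{-(d-k)z/2}$. Hence
$$\mathbb P(E,\ x_1\in\mathcal B,\ E_t)\ge\tfrac12\big(1-e^{-t/4}\big).$$
Choose $t$ and $c$ small, and then $M$ large. This contradicts (26). $\square$
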